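# ON THE HYPERBOLICITY OF THE FULL RENORMALIZATION HORSESHOE FOR MULTIMODAL MAPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalization horseshoe of real multimodal maps is uniformly hyperbolic, for any number of critical points, any even critical orders and arbitrary unbounded combinatorics. The main step is a uniform bound on the angle between the stable and unstable spaces. It follows from a Poincaré inequality for Thurston's push-forward operator, and it also holds for complex maps with unbranched a priori bounds.

## 1. Introduction and statement of results

Fix integers $b\ge1$ and $d_1,\dots,d_b\ge2$. Let $\mathbf C$ be the disjoint union of $b$ copies of $\mathbb C$. In this paper a *polynomial-like map* is a map $f\colon U=\bigcup U_i\to V=\bigcup V_i$ with the following properties.

- $U_i\Subset V_i$ are simply connected domains in the $i$th plane.
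- For some cyclic permutation $\sigma$, each $f\colon U_i\to V_{\sigma(i)}$ is proper and holomorphic of degree $d_i$. It is normalized by $f(z)=t_i+z^{d_i}+O(z^{d_i+1})$ at the origin $0_i$.
- The critical points $0_i$ never leave $U$.

Put $U^m:=f^{-m}V$ and $K:=\bigcap_mU^m$. Let $P$ be the closure of the critical orbits. We say that $f$ is *$L$-bounded* if
$$B(0,1/L)\subset U_i,\qquad V_i\subset B(0,L),\qquad \operatorname{dist}(U_i,\partial V_i)\ge1/L .$$

A polynomial-like map $g$ is a *renormalization* of $f$ if there are a map $\Lambda$, linear on each plane, and times $p_i$ with $\sum p_i>b$, such that $\Lambda\circ g=f^{p_i}\circ\Lambda$ on $U_{g,i}$. For $0\le j<p_i$ there is then a univalent map $\psi$ on $g(U_{g,i})$ with $\psi\circ g=f^{p_i-j}\circ\Lambda$. We call it a *cycle branch* of length $j$. The sets $\psi(P_g)$ cover $P_f$. The renormalization is *unbranched* if these sets are pairwise disjoint and $\Lambda(V_g)\cap P_f=\Lambda(P_g)$.

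An *$L$-tower* is a sequence of $L$-bounded maps $f_n$, indexed by $\mathbb N$ or $\mathbb Z$, in which $f_{n+1}$ is an unbranched renormalization of $f_n$ and $\Lambda(V_{n+1})\subset U_n^{b+3}$. There is no restriction on the periods.

Suppose that the $d_i$ are even. A real map is renormalizable if it has a cycle of intervals, of period greater than $b$, which contains all the critical points. The cycle of least period defines the operator $\mathcal R$. The *full horseshoe* consists of the bi-infinite orbits of $\mathcal R$ whose moduli are bounded below. By the complex bounds, there are $L$ and $N$, depending only on the degrees, such that each of these orbits contains a real $L$-tower whose steps are $\mathcal R^N$ or $\mathcal R^{N+1}$ (see the Appendix). As is customary, we work with these iterates.

The tangent space at $f_n$ is the Banach space $\mathcal B_n$ of bounded holomorphic functions $v$ on $U_n^2$ with $v=v(0_i)+O(z^{d_i+1})$ at each $0_i$, under the sup norm. Let $D_{m,n}\colon\mathcal B_m\to\mathcal B_n$ be the derivative of renormalization from level $m$ to level $n$. A vector $v$ is *horizontal* if
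$$v=\delta_f\alpha:=\alpha\circ f-f'\alpha\quad\text{on }P$$
for some quasiconformal vector field $\alpha$. The horizontal vectors form a subspace $E^h_n$, the tangent space to the hybrid class.

**Theorem 1** (Hyperbolicity of the full horseshoe). *Let the degrees be even. There are $C$ and $\theta<1$, depending only on $L$ and the degrees, such that every real $L$-tower $(f_n)_{n\in\mathbb Z}$ has an invariant splitting*
$$\mathcal B_n=E_n^h\oplus E_n^u,\qquad \dim E^u_n=b .$$
*Both projections have norm at most $C$, and for $m\le n$,*
$$\|D_{m,n}v\|\le C\theta^{n-m}\|v\|\ \text{ on }E_m^h,\qquad \|D_{m,n}v\|\ge C^{-1}\theta^{m-n}\|v\|\ \text{ on }E_m^u .$$

For one critical point, hyperbolicity is due to Lanford [Lan] for period doubling and to Lyubich [Lyu99] for bounded type, after the work of Sullivan [Su] and McMullen [McM96]. The full unimodal horseshoe was treated by Lyubich [Lyu02] and by Avila and Lyubich [AL]. Smania gave an infinitesimal approach to the Feigenbaum fixed point [Sm03], which is our starting point. He later proved hyperbolicity for multimodal maps of *bounded* type [Sm20]. For unbounded multimodal combinatorics, Wang [Wa] constructed the full horseshoe; see also [LSW] for the structure of hybrid classes. To our knowledge the uniform hyperbolicity of this horseshoe was open for every $b\ge2$.

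The difficulty is that the operators $D_{n,n+1}$ are not uniformly bounded, and the horseshoe is not compact. One step of very large period might press the unstable space against the hybrid class. For $b=1$ the transverse direction can be studied with holomorphic motions and the Koebe theorem in the parameter plane, and these tools are lost for $b\ge 2$. The next theorem excludes such a collapse. It needs no real symmetry.

**Theorem 2** (Uniform transversality). *There are $C$ and $\theta<1$, depending only on $L$ and the degrees, such that for every $L$-tower, every $n\ge0$ and every $v\in\mathcal B_0$,*
$$\|D_{0,n}v\|\le C\big(\|v\|+\operatorname{dist}(D_{0,n}v,E_n^h)\big),\tag{1}$$
$$\operatorname{dist}(v,E_0^h)\le C\theta^n\operatorname{dist}(D_{0,n}v,E_n^h).\tag{2}$$

**Corollary 3.** *Suppose that an $L$-tower starts at a member of the polynomial family $(z^{d_i}+t_i)_i$, $t\in\mathbb C^b$. Let $v_n$ be the derivative of $f_n$ in a direction $v\in\mathbb C^b$. Then*
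$$\|v_n\|\ge C^{-1}\theta^{-n}|v|,\qquad \operatorname{dist}(v_n,E^h_n)\ge C^{-1}\|v_n\| .$$
*For even degrees this applies, with universal constants, at every real infinitely renormalizable parameter.*

These results concern the derivative of renormalization. We do not prove that the unstable manifolds have uniform size, or that the infinitely renormalizable parameters have measure zero.

The method rests on the contraction of quadratic differentials under push-forward. This idea is due to Thurston [DH93], and was applied to transversality by Tsujii [Ts], A. Epstein and Levin. McMullen [McM89] obtained definite contraction from local geometry. The new ingredient is Proposition 4.1, whose constants depend on the geometry of one level and not on how orbits travel between levels. We claim no novelty for the phenomenon of horizontal contraction (see [AL], [Wa]), but we include a short proof of the form we need.

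## 2. Preliminaries

The constants $C,c>0$, and those implicit in $\asymp$, depend only on $L$ and the degrees unless a subscript says otherwise.

The $L$-bounded maps form a precompact family in the Carathéodory topology, with polynomial-like limits [McM94, Ch. 5]. In particular $\operatorname{dist}(U^{m+1},\partial U^m)\ge c_m$, and $|f'(z)|\asymp|z|^{d_i-1}$ on $U^2$. For each map let $W$ be the $1/(2L)$-neighborhood of $U$. Fix also a smooth function $0\le\chi\le1$, compactly supported in $U^{b+2}$, with $\chi=1$ near $\overline{U^{b+3}}$ and $|\nabla\chi|\le C$.

### 2.1. Geometry of cycles

Fix a tower, and write $f=f_0$ and $P=P_0$. Each $f_n$ is an unbranched renormalization of $f$. Let $\Psi_n$ be its set of cycle branches, and put $r_\psi:=|\psi'(0)|$. Each branch is defined on one component of $V_n$, and expressions such as $\psi(W_n)$ refer to that component. We often identify $V_n$ with $\Lambda(V_n)$. Note that $\psi(V_n)\cap P=\psi(P_n)$.

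**Lemma 2.1.**

1. *$r_\psi\le C\theta_1^n$ for $\psi\in\Psi_n$, where $\theta_1<1$.*
2. *If $\psi,\tilde\psi\in\Psi_n$ and $\psi(W_n)$ meets $\tilde\psi(W_n)$, then $r_\psi\asymp r_{\tilde\psi}$. For given $\psi$ there are at most $C$ such $\tilde\psi$.*
3. *For $\epsilon>0$, the sets $\psi\{z\in W_n:\operatorname{dist}(z,P_n)\ge\epsilon\}$, over all $n\geq1$ and $\psi\in\Psi_n$, cover each point at most $C_\epsilon$ times. In particular $\sum_n\sum_{\Psi_n}r_\psi^2\le C$.*

*Proof.* A one-step cycle branch maps a component of $V_{k+1}$ into $U_k$. So it contracts the hyperbolic metrics, from $V_{k+1}$ to $V_k$, by a definite factor. This gives the first claim.

By the Koebe theorem, for $z\in W_n$,
$$|\psi(z)-\psi(0)|\le Cr_\psi,\qquad B(\psi(z),cr_\psi)\subset\psi(V_n).\tag{3}$$
If $\tilde\psi\ne\psi$, then $\tilde\psi(0)\notin\psi(V_n)$. At a common point of the two images, (3) therefore gives $cr_\psi\le Cr_{\tilde\psi}$, and symmetrically. The points $\tilde\psi(0)$ are $cr_\psi$-separated and lie within $Cr_\psi$ of $\psi(0)$. This gives the second claim.

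A point $x$ in one of the sets of the third claim has $c\epsilon r_\psi\le\operatorname{dist}(x,P)\le Cr_\psi$. Suppose that $x$ lies in the sets of $\psi\in\Psi_n$ and $\tilde\psi\in\Psi_{n+k}$. Write $\tilde\psi=\psi_1\circ\psi_2$ with $\psi_1\in\Psi_n$. The first two claims give $r_{\tilde\psi}\le C\theta_1^kr_{\psi_1}\le C\theta_1^kr_\psi$. Hence $k\le C_\epsilon$, and the second claim bounds the multiplicity at each level. Comparing areas gives the last assertion. $\square$

It follows that $P$ is a minimal Cantor set of zero area. So $f$ has no attracting or parabolic cycles and no Siegel discs, and $K$ has empty interior. The part of $P$ in each plane has diameter at least $c$, since otherwise $f^b$ would have an attracting fixed point near $0_i$. The same statements hold at every level.

### 2.2. Vector fields and differentials

A *quasiconformal vector field* is a continuous function $\alpha$ on $\mathbf C$ with $\bar\partial\alpha\in L^\infty$ and $\alpha=O(|z|\log|z|)$ at infinity. We use the standard compactness estimate [GL]: if $\alpha(x)=\alpha(y)=0$, then
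$$|\alpha(z)|\le C_R\|\bar\partial\alpha\|_\infty|x-y|\qquad\text{for }|z-x|\le R|x-y|.\tag{4}$$

Let $\tilde{\mathcal B}\supset\mathcal B$ be defined by the weaker condition $v=v(0_i)+O(z^{d_i-1})$. Comparing the coefficients of $z^{d_i-1}$ and $z^{d_i}$ shows that
$$\tilde{\mathcal B}=\mathcal B\oplus\{\delta_fa:\ a\text{ affine on each plane}\},$$
with uniformly bounded projections. To *normalize* a vector is to project it to $\mathcal B$. With $p=p_i$, the vector $D_{0,n}v$ is the normalization of
$$\sum_{j=0}^{p-1}(f^{p-1-j})'\circ f^{j+1}\cdot v\circ f^j,\tag{5}$$
read in the coordinates of level $n$. For $v=\delta_f\alpha$ this sum telescopes, so $D_{0,n}E_0^h\subset E_n^h$.

For a Beltrami differential $\mu$ and a quadratic differential $Q$ on $V$, put
$$f^*\mu=1_U\,\frac{\overline{f'}}{f'}\,\mu\circ f,\qquad f_*Q(w)=\sum_{f(z)=w}\frac{Q(z)}{f'(z)^2},\qquad\langle\mu,Q\rangle=\int_V\mu Q .$$
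Then $\langle f^*\mu,Q\rangle=\langle\mu,f_*Q\rangle$. We write $f_*|Q|$ for the push-forward of the area density $|Q|$.

Let $\mathcal Q$ be the space of integrable holomorphic quadratic differentials on $V\setminus P$. It is invariant under $f_*$. Call $\tau\in L^\infty(V)$ *trivial* if it annihilates $\mathcal Q$. Let $\mathcal C$ be the Cauchy transform, taken in each plane, so that $\bar\partial\mathcal C\tau=\tau$. By Bers' approximation theorem [Be], $\tau$ is trivial exactly when $\mathcal C\tau$ vanishes on $P$ and outside $V$. If $\tau$ is trivial, then so is $f^*\tau$, and
$$f'\cdot\mathcal C(f^*\tau)=(\mathcal C\tau)\circ f\quad\text{on }U.\tag{6}$$
Indeed, for noncritical $z\in U$, the push-forward of $1/(\zeta-z)$ differs from $1/\big(f'(z)(w-f(z))\big)$ by an element of $\mathcal Q$.

To $v\in\tilde{\mathcal B}$ we attach
$$\xi_v:=\frac{\chi v}{f'},\qquad \nu_v:=\frac{v\,\bar\partial\chi}{f'},\qquad\mu_v:=\sum_{k\ge0}f^{k*}\nu_v .\tag{7}$$
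The terms of the series have disjoint supports. So $\|\mu_v\|_\infty\le C\|v\|$ and $\mu_v-f^*\mu_v=\nu_v$.

### 2.3. Cancellation

For an $L$-bounded map $g$, let $A^m:=U^{m+1}\setminus U^{m+2}$, and define
$$\operatorname{loss}_m(\phi):=\|1_{A^m}\phi\|_1-\|g^m_*(1_{A^m}\phi)\|_1\ \ge0 .$$

**Lemma 2.2.** *For every $\eta>0$ there is $M$ such that, for every $L$-bounded $g$ and every integrable holomorphic quadratic differential $\phi$ on $W$,*
$$\int_U|\phi|\le\eta\int_W|\phi|+M\sum_{m\le M}\operatorname{loss}_m(\phi).$$

*Proof.* We may work in one plane. If the claim fails, there are $g_k$ and $\phi_k$ with $\int_W|\phi_k|=1$, $\int_U|\phi_k|\ge\eta$, and $\operatorname{loss}_m(\phi_k)\to0$ for each $m$. Pass to a subsequence along which $g_k\to g$ and the closures of their domains converge to a compact set $X\subset V_g$. We may also assume that $\phi_k\to\phi\not\equiv0$ on a connected neighborhood of the relevant component of $X$.

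Fix $m$. Let $G=g^m$, of degree $D\ge2^m$. In each plane take an annulus compactly contained in $V_g\setminus X$ which surrounds $X$. Let $Y$ be the $g$-preimage of these annuli in the target plane of $G$. Then $G\colon G^{-1}Y\to Y$ is a cyclic covering, and $|G_*\phi|=G_*|\phi|$ on $Y$.

Let $T$ generate the deck group. The meromorphic function $T^*\phi/\phi$ is positive almost everywhere, so it is constant. Since $T^D=\mathrm{id}$, the constant is $1$. Thus $\phi=(\phi_1\circ G)\,G'^2$ on $G^{-1}Y$, for some holomorphic $\phi_1$.

Take an essential Jordan curve $\gamma\subset Y$ avoiding the zeros of $\phi_1$. By the argument principle, the number of zeros of $\phi$ inside $G^{-1}\gamma$ is
$$D\cdot\operatorname{wind}(\phi_1,\gamma)+2(D-1)\equiv-2\pmod D .$$
So $\phi$ has at least $2^m-2$ zeros in $X$. As $m$ is arbitrary, $\phi\equiv0$, a contradiction. $\square$

The next proof is McMullen's argument [McM94].

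**Lemma 2.3.** *No map of a tower has a nonzero invariant Beltrami differential supported on $K$.*

*Proof.* Let $\tau$ be one, with $|\tau|\in\{0,1\}$. Almost every orbit in $K$ converges to $P$ [McM94, Thm. 3.9]. Choose a Lebesgue point $x$ of $\tau$ which has this property, is not precritical, and satisfies $|\tau(x)|=1$.

The orbit of $x$ enters every $U_n$. The inverse branch $h_n$ of its first entry is univalent on $V_n$. Indeed, the pullback of $V_n$ either follows the cycle without reaching $U_n$, or leaves the cycle and avoids $P$ from then on. The entry times tend to infinity and $x$ is in the Julia set, so $h_n'(0)\to0$.

Put $\phi_n=\overline{\tau(x)}\,h_n'^2/|h_n'(0)|^2$. Then $|\phi_n|\asymp1$ on $W_n$, and $\int_{W_n}\big||\phi_n|-\tau\phi_n\big|\to0$. Since $\tau$ is $f_n$-invariant, $\operatorname{loss}_m(\phi_n)\to0$ for every $m$. This contradicts Lemma 2.2. $\square$

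## 3. The horizontal space and its contraction

**Proposition 3.1** (cf. [Lyu99], [ALdM]). *In any tower, $E^h$ is closed of codimension $b$. If $v\in E^h$, then $\chi v=\delta_f\alpha$ on $U$, where $\alpha=-\mathcal C\mu_v$.*

*Proof.* Let $H$ be the space of integrable holomorphic quadratic differentials on $V$. For $v\in\tilde{\mathcal B}$ let $\ell_v:=\langle\mu_v,\cdot\rangle\in H^*$. We first show that $v$ is horizontal if and only if $\ell_v=0$.

Suppose that $\ell_v=0$. Then $\alpha$ vanishes outside $V$, and hence outside $U^{b+2}$. The function $\chi v-\delta_f\alpha$ is holomorphic on $U$, because $\mu_v-f^*\mu_v=\nu_v$. It vanishes near $\partial U$, so it is zero.

Conversely, let $v=\delta_f\beta$ on $P$. We may take $\beta$ compactly supported in $V$. The field $(\beta\circ f-\chi v)/f'$, extended by zero outside $U$, is continuous at the critical points and quasiconformal. It agrees with $\beta$ on $P$, since $P$ is perfect. Hence $\tau:=\bar\partial\beta+\mu_v$ differs from $f^*\tau$ by a trivial differential. A weak limit of the averages $\frac1k\sum_{j<k}f^{j*}\tau$ is invariant and supported on $K$, so it vanishes by Lemma 2.3. Thus $\tau$ is trivial, and $\ell_v=-\langle\bar\partial\beta,\cdot\rangle=0$ on $H$.

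It remains to show that $v\mapsto\ell_v$ has rank $b$. Let $H_0\subset H$ be defined by the $b$ conditions $\operatorname{Res}_{0_i}(\phi/f')=0$. They say that $f_*\phi$ has no poles. The operator $f_*\colon H_0\to H$ is compact, and $\|f_*\phi\|_1\le\int_U|\phi|<\|\phi\|_1$ for $\phi\neq0$. So $(1-f_*)H_0$ is closed of codimension $b$ in $H$. Every $\ell_v$ vanishes on it, since
$$\ell_v(\phi-f_*\phi)=\langle\nu_v,\phi\rangle=-\pi\sum_i v(0_i)\operatorname{Res}_{0_i}(\phi/f')=0 .$$

Now let $\phi\in H$ be annihilated by every $\ell_v$. The series $Q=\sum_kf^k_*\phi$ converges locally in $L^1$ on $V\setminus K$, and $\langle\nu_v,Q\rangle=0$ for all $v$. Taking $v/f'$ to be a polynomial shows that $Q$ extends holomorphically across $K$. Taking $v$ locally constant shows that $Q\in H_0$. Hence $\phi=Q-f_*Q\in(1-f_*)H_0$. $\square$

For $v\in E^h$, let $|v|_*$ be the infimum of $\|\bar\partial\alpha\|_\infty$ over the quasiconformal fields with $v=\delta_f\alpha$ on $U^{b+3}$. By (5), renormalization simply rescales such an $\alpha$ and adds an affine field. With (4) and Proposition 3.1 this gives, for $n\ge1$ and $v\in E_0^h$,
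$$|D_{0,n}v|_*\le|v|_*,\qquad \|D_{0,n}v\|\le C|v|_*\le C\|v\| .\tag{8}$$

The following proof is an infinitesimal version of Sullivan's Teichmüller argument [Su].

**Proposition 3.2.** *In a real tower with even degrees, $\|D_{0,n}v\|\le C\theta^n\|v\|$ for $v\in E^h_0$, with $\theta<1$.*

*Proof.* By (8), it suffices to find uniform $n'$ and $\theta'<1$ such that $|D_{0,n'}v|_*\le\theta'$ whenever $v$ is real and $|v|_*<1$. Choose a real-symmetric $\alpha$ representing $v$, with $\mu=\bar\partial\alpha$ of norm at most $1$. Then $\mu$ is invariant on $U^{b+3}$, and it vanishes on $K$ by Lemma 2.3.

*Step 1: a better extension from $K_n$.* For $0<t<1$ let $h$ be a real-symmetric quasiconformal map with dilatation $t\mu$. It conjugates a restriction of $f$ to a real polynomial-like map whose moduli are bounded below in terms of $L$ and $t$. By the complex bounds (Proposition A.1), for some $n=n(L,t)$ the map $hf_nh^{-1}$ has an $L_0$-bounded representative.

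Real hybrid equivalent maps with definite moduli are conjugate near their Julia sets by a real quasiconformal homeomorphism of bounded dilatation [DH85]. So $h|K_n$ extends to a $\kappa$-quasiconformal homeomorphism of $\mathbf C$, where $\kappa$ does not depend on $t$. Fix $t$ by $(1+t)/(1-t)=2\kappa$.

In each plane $K_n$ is a full continuum, so the two extensions are isotopic relative to any finite subset of $K_n\cup\{\infty\}$. Let $q$ be a rational quadratic differential with poles in this set and $\|q\|_1=1$. The Reich–Strebel inequality [GL] gives
$$\frac1\kappa\le\int|q|\,\frac{\big|1-t\mu q/|q|\big|^2}{1-t^2|\mu|^2}\le\frac1{2\kappa}+\frac{2t}{1-t^2}\Big(1-\operatorname{Re}\int\mu q\Big).$$
Hence $|\int\mu q|\le\theta_0$ for a uniform $\theta_0<1$. By Hahn–Banach there is a quasiconformal field $\beta$ with $\beta=\alpha$ on $K_n$ and $\|\bar\partial\beta\|_\infty\le\theta_0$.

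*Step 2: restoring invariance.* Work at level $n$, with $g=f_n$ and $\gamma=\beta-\alpha$. By (4), $|\gamma(z)|\le C\operatorname{dist}(z,K)$ on $V$. For a large integer $M$, put
$$\rho=\frac{\chi-\chi\circ g^M}M,\qquad\tilde\alpha=\alpha+\sum_{j\ge0}\frac{(\rho\gamma)\circ g^j}{(g^j)'},$$
with undefined terms taken to be zero. By Koebe, $|\gamma\,\bar\partial\rho|\le C/M$, and an orbit meets the support of $\bar\partial\rho$ at most twice. Also $\rho\geq0$ and $\sum_j\rho\circ g^j\le1$, with equality on $U'\setminus K$, where $U':=U^{b+3+M}$.

The partial sums have uniformly bounded $\bar\partial$-derivatives, which converge pointwise. So $\tilde\alpha$ is quasiconformal. On $U'$ we have $\delta_g\tilde\alpha=\delta_g\alpha$ and
$$\bar\partial\tilde\alpha=\sum_j(\rho\circ g^j)\,g^{j*}\bar\partial\beta+\sum_jg^{j*}(\gamma\,\bar\partial\rho),\qquad|\bar\partial\tilde\alpha|\le\theta_0+C/M .$$

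Write $\tilde\alpha=\mathcal C(1_{U'}\bar\partial\tilde\alpha)+\omega$, with $\omega$ holomorphic on $U'$. In the coordinates of a level $n'>n$, with $n'-n$ large, the field $\omega$ is within $C_M\theta_1^{n'-n}$ of an affine field on $B(0,2L)$. Cutting off the difference, we get
$$|D_{0,n'}v|_*\le\theta_0+C/M+C_M\theta_1^{n'-n}.$$
Choose $M$ large, and then $n'$. $\square$

## 4. A Poincaré inequality for the push-forward

From now on the tower may be complex. Fix a level $n\ge1$.

Let $\psi\in\Psi_n$. If $\psi$ is the longest cycle branch on its domain, then $f^{-1}\psi(V_n)$ is a component of $U_n$. Otherwise one component of $f^{-1}\psi(V_n)$ is the image of the next cycle branch. The other components avoid $P$, and are the images of univalent branches $s$ with $f\circ s=\psi$. We call these the *side branches*, and denote the finite set of them by $\mathcal S$.

For $Q\in\mathcal Q$, define
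$$\Theta_nQ:=\sum_{s\in\mathcal S}s^*Q,\qquad s^*Q=(Q\circ s)\,s'^2 .$$
This is the part of $Q$ which reaches $V_n$ from outside the cycle. It is holomorphic on all of $V_n$, including $P_n$.

**Proposition 4.1.** *For every $Q\in\mathcal Q$, every $n,N\ge1$ and every $\eta>0$,*
$$\int_{U_n}|\Theta_nQ|\le C\,\|Q-f_*Q\|_1,\qquad\sum_{n=1}^N\int_{U_n}|\Theta_nQ|\le(\eta N+C_\eta)\,\|Q-f_*Q\|_1 .$$

Write $e:=Q-f_*Q$. We will apply Lemma 2.2 to $\Theta_nQ$. The next two lemmas control the two terms on its right side.

**Lemma 4.2.** $\displaystyle\int_{W_n}|\Theta_nQ|\le C_1\Big(\|e\|_1+\int_{U_n}|\Theta_nQ|\Big)$.

*Proof.* Let $\mathcal G$ be the set of inverse branches of iterates of $f$ which are defined on a component of $V_n$ and whose image avoids $P$. Call $h'$ a child of $h$ if $f\circ h'=h$. Then $\mathcal G$ is a forest with set of roots $\mathcal S$, and
$$h^*e=h^*Q-\sum_{h'\text{ child of }h}h'^*Q .\tag{9}$$
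Every univalent inverse branch on a component of $V_n$ belongs to $\mathcal G$ or to $\Psi_n$.

In the coordinates of level $n$, let $\Delta=\bigcup_iB(0_i,\epsilon)$ and $\Delta'=\bigcup_iB(0_i,1/(2L))$. By Koebe we can fix $\epsilon=\epsilon(L)$ so that the following holds: if $h$ is univalent on a component of $V_n$, omits the critical points, and $h(W_n)$ meets $\Delta$, then $h(W_n)\subset\Delta'$. A cycle branch $\psi$ of positive length omits the critical points and has $\psi(0)\notin V_n$. Therefore
$$\psi(W_n)\cap\Delta=\varnothing\quad\text{for every cycle branch of positive length.}\tag{10}$$

Call $h\in\mathcal G$ *deep* if $h(\Delta)$ meets $\Delta$. If $h$ is deep and $k\in\mathcal G$ is defined on the plane containing its image, then $k\circ h$ is defined on $W_n$ and extends to a descendant of $h$. Let $\mathcal T$ be what remains of $\mathcal G$ after removing all these compositions. It is a subforest containing $\mathcal S$.

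*The sets $h(\Delta)$, $h\in\mathcal T$, are pairwise disjoint.* Suppose that $h(z)=\tilde h(\tilde z)$ with $z,\tilde z\in\Delta$, where $h$ and $\tilde h$ have lengths $j\le\tilde\jmath$. If $j=\tilde\jmath$, then $h=\tilde h$. Otherwise $k=f^j\circ\tilde h$ has positive length and sends $\tilde z$ to $z$. By (10) it belongs to $\mathcal G$, and it is deep. So $\tilde h=h\circ k\notin\mathcal T$.

*A Carleson estimate.* For $\phi\in\mathcal Q$,
$$\sum_{h\in\mathcal T}\int_{W_n}|h^*\phi|\le C\|\phi\|_1.\tag{11}$$
To see this, let $F$ be the Hardy–Littlewood maximal function of $|\phi|^{1/2}$. The function $|\phi|^{1/2}$ is subharmonic on $h(V_n)$, and (3) holds for $h$. Hence $\sup_{h(W_n)}|\phi|\le CF(x)^2$ for every $x\in h(\Delta)$. The sets $h(W_n)$ and $h(\Delta)$ have comparable areas. By disjointness, the left side of (11) is at most $C\int F^2\le C\|\phi\|_1$.

*The boundary of $\mathcal T$.* We claim that the removed branches whose parent lies in $\mathcal T$ are exactly the $s\circ h$, with $s\in\mathcal S$ and $h\in\mathcal T$ deep, and that each arises once. Such a branch clearly has this form. For the converse and the uniqueness, it suffices to exclude an equality $s\circ h=k\circ\tilde h$ with $k\in\mathcal G$ and $\tilde h\ne h$ deep.

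If $\tilde h$ is longer than $h$, then $\tilde h=\psi\circ h$ for a cycle branch $\psi$ of positive length, contrary to (10). If $\tilde h$ is shorter, then $h=k'\circ\tilde h$, where $k'$ is a forward image of $k$ of positive length. By (10), $k'\in\mathcal G$, contrary to $h\in\mathcal T$. This proves the claim.

Now sum (9) over $\mathcal T$. We obtain, on $W_n$,
$$\Theta_nQ=\sum_{h\in\mathcal T}h^*e+\sum_{h\in\mathcal T\text{ deep}}h^*(\Theta_nQ).$$
The rearrangement is justified by (11) and by the boundedness on $\Delta'$ of the finitely many $s^*Q$. The first sum has integral at most $C\|e\|_1$, by (11). In the second, the sets $h(W_n)$ lie in $\Delta'$, and by disjointness the sum of their areas is at most $C$. Finally $\sup_{\Delta'}|\Theta_nQ|\le C\int_{U_n}|\Theta_nQ|$. $\square$

**Lemma 4.3.** *For every $m$, $\displaystyle\sum_{n\ge1}\operatorname{loss}_m(\Theta_nQ)\le C_m\|e\|_1$, where the $n$th loss is computed with $f_n$.*

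*Proof.* Put $\lambda:=f_*|Q|-|f_*Q|+2|e|\geq0$. Since $\|f_*Q\|_1\ge\|Q\|_1-\|e\|_1$, we have $\int\lambda\le3\|e\|_1$.

For a measurable integrable differential $r$, put
$$\mathcal E(r):=\int\big(|r|+|Q-r|-|Q|\big)\ge0 .$$
The integrand vanishes where $r=0$ and where $r=Q$. Suppose that $r$ vanishes outside $Y\subset U$. On $f(Y)$ use the inequalities $|Q-f_*r|\le f_*|Q-r|+|e|$ and $|Q|\ge|f_*Q|-|e|$. They give
$$\mathcal E(f_*r)+\big(\|r\|_1-\|f_*r\|_1\big)\le\mathcal E(r)+\int_{f(Y)}\lambda .\tag{12}$$

Fix $n$ and a component of $V_n$, with cycle branches $\psi_0,\dots,\psi_{p-1}$ indexed by length. Let $Y_j$ be the union of the sets $s(A^m)$, over the side branches with $f\circ s=\psi_j$. Define
$$r_{p-1}=0,\qquad r_j=f_*(r_{j+1}+1_{Y_j}Q).$$
Then $r_j$ vanishes outside $\psi_j(A^m)$, and $r_0=1_{A^m}\Theta_nQ$ on this component. The set $Y_j$ is disjoint from $\psi_{j+1}(A^m)$, so adding $1_{Y_j}Q$ does not change $\mathcal E(r_{j+1})$.

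Apply (12) at each of these steps, and then along the orbit of $r_0$ for $m$ returns. The result bounds the loss of $r_0$ by a sum of integrals of $\lambda$ over sets $\psi(A^k)$, with $\psi\in\Psi_n$ and $k\le m$. Each set occurs at most $C_m$ times. Since $\operatorname{dist}(A^k,P_n)\ge c_m$, the third part of Lemma 2.1 lets us sum over all $n$. $\square$

*Proof of Proposition 4.1.* We may assume $\eta\le1$. Apply Lemma 2.2 with $\eta/(2C_1)$, insert Lemma 4.2, and absorb the integral over $U_n$ into the left side. This gives
$$\int_{U_n}|\Theta_nQ|\le\eta\|e\|_1+2M\sum_{m\le M}\operatorname{loss}_m(\Theta_nQ).$$
Both assertions now follow from Lemma 4.3. $\square$

## 5. Hyperbolicity of the full horseshoe

By duality, Proposition 4.1 lets us realize any perturbation of $f_n$ by a perturbation of $f$, with a bounded horizontal error.

**Proposition 5.1** (Lifting). *For every $n\ge1$ and $w\in\mathcal B_n$ there is $v\in\mathcal B_0$ with*
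$$D_{0,n}v-w\in E^h_n,\qquad\|v\|+\|D_{0,n}v\|\le C\|w\| .$$

*Proof.* Assume $\|w\|\le1$. Form $\xi=\xi_w$, $\nu=\nu_w$ and $\mu_w$ as in (7), for the map $g=f_n$. Carry them to the plane of $f$ by $\Lambda$, treating $\xi$ as a vector field.

*Step 1: a Beltrami differential.* Put
$$\hat\mu:=\sum_{\psi\in\Psi_n}\psi_*\mu_w,\qquad\check\mu:=\sum_{s\in\mathcal S}s_*\mu_w .$$
By Lemma 2.1, $\|\hat\mu\|_\infty\le C$. Since $g^*\mu_w=\mu_w-\nu$, we have $\hat\mu-f^*\hat\mu=\nu-\check\mu$. By Proposition 4.1,
$$|\langle\check\mu,Q\rangle|=|\langle\mu_w,\Theta_nQ\rangle|\le C\|Q-f_*Q\|_1\qquad(Q\in\mathcal Q).$$
The Hahn–Banach theorem gives $\mu'$ with $\|\mu'\|_\infty\le C$ and $\langle\mu',Q-f_*Q\rangle=\langle\check\mu,Q\rangle$ on $\mathcal Q$. So $\mu:=\hat\mu+\mu'$ has norm at most $C$, and
$$\tau:=\mu-f^*\mu-\nu\quad\text{is trivial.}$$

*Step 2: the vector $v$.* For $j\ge0$ put
$$\alpha_j:=\mathcal C\Big(f^{j*}\mu+\sum_{k<j}f^{k*}\nu\Big).$$
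Then $\alpha_j-\alpha_{j+1}=\mathcal C(f^{j*}\tau)$, so all the $\alpha_j$ agree on $P$. By (6), the function
$$v:=\alpha_j\circ f-f'\alpha_{j+1}+f'\xi\tag{13}$$
does not depend on $j$. Its $\bar\partial$-derivative vanishes on $U$, and $v=v(0_i)+O(z^{d_i-1})$ at each critical point. Taking $j=0$ and applying the maximum principle on $U^2$, on whose boundary $\xi=0$, gives $\|v\|\le C$.

*Step 3: its image.* Let $p=p_i$ be a return time. In the $j$th term of (5), use (13) with index $p-1-j$. In the coordinates of level $n$, the sum telescopes on $U_n^2$ to
$$\alpha_0\circ g-g'\alpha_p+\chi w+\sum_\psi\Big(\frac{\xi\circ\psi}{\psi'}\Big)\circ g,\tag{14}$$
where $\psi$ runs over the cycle branches of positive length on $g(U_{n,i})$. On $P_n$ the last sum vanishes, because the renormalization is unbranched. There (14) equals $\delta_g\alpha_0+w$. So $D_{0,n}v-w$ is horizontal.

We now bound (14). By Lemma 2.1, at most $C$ of the sets $\psi(U_n)$ meet $U_n$, and each of them has the size of the component that it meets. By (10), those of positive length stay a definite relative distance from the pole of $\xi$. So the last sum is at most $C$.

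A point in the support of $\nu$ lies in $U_n^{b+2}$, so it follows the sets $\psi(U_n)$ for a full period of the cycle. During that time it visits $U_n$ at most $C$ times. Hence $\|\sum_{k<p}f^{k*}\nu\|_\infty\le C$, and $\|\bar\partial\alpha_p\|_\infty\le C$.

In each plane choose two points of $P_n$ at distance at least $c$. Let $a$ be the affine field which agrees with $\alpha_0$, and hence with $\alpha_p$, at these points. By (4), both $\alpha_0-a$ and $\alpha_p-a$ are bounded by $C$ on $V_n$. So (14) is $\delta_ga$ plus a function bounded by $C$, and its normalization has norm at most $C$. Finally, normalize $v$. $\square$

**Proof of Theorem 2.** Let $\bar D_{m,n}$ be the map induced by $D_{m,n}$ on the quotients $\mathcal B/E^h$. It is onto by Proposition 5.1, and the quotients have dimension $b$. So it is invertible, and
$$\|\bar D_{m,n}^{-1}\|\le C .\tag{15}$$

Given $v$, choose $w\equiv D_{0,n}v$ modulo $E^h_n$ with $\|w\|\le2\operatorname{dist}(D_{0,n}v,E_n^h)$. Let $v'$ be the lift of $w$. Then $v-v'$ is horizontal, so by (8),
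$$\|D_{0,n}v\|\le\|D_{0,n}v'\|+C\|v-v'\|\le C(\|w\|+\|v\|).$$
This is (1).

For (2), let $z\in\mathcal B_N/E^h_N$ be a unit vector. For $1\le n\le N$ use (15) to choose a representative $w_n$ of $\bar D_{n,N}^{-1}z$ with $\|w_n\|\le C$. Let $v_n$ be its lift, and let $\xi_n,\nu_n,\hat\mu_n,\check\mu_n$ be the objects used to construct it. Each $v_n$ represents $\bar D_{0,N}^{-1}z$.

We now lift all the $w_n$ at once. The second inequality of Proposition 4.1 gives $\mu'$ such that
$$\|\mu'\|_\infty\le C(\eta N+C_\eta),\qquad\mu'-f^*\mu'-\sum_n\check\mu_n\ \text{ is trivial}.$$
Put $\mu=\mu'+\sum\hat\mu_n$ and
$$v=(\mathcal C\mu)\circ f-f'\,\mathcal C\Big(f^*\mu+\sum\nu_n\Big)+f'\sum\xi_n .$$
As before, $v\in\tilde{\mathcal B}_0$, and $v=\delta_f(\mathcal C\mu)+f'\sum\xi_n$ on $P$. So $v-\sum v_n$ is horizontal, and $v$ represents $N\bar D_{0,N}^{-1}z$.

The differentials $\hat\mu_n$, $\nu_n$ and $f^*\hat\mu_n$ are bounded by $C$ and supported in $U^3$. By Lemma 2.1, $\sum_n(\|\hat\mu_n\|_1+\|\nu_n\|_1)\le C$. Treating small discs about the critical points separately gives $\sum_{n\le N}\|f^*\hat\mu_n\|_1\le\eta N+C_\eta$. Outside $U^2$, the Cauchy transforms of these differentials are bounded by $C$ times their $L^1$ norms. Evaluating $v$ on $\partial U^2$, we get $\|v\|\le C(\eta N+C_\eta)$. Therefore
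$$\|\bar D_{0,N}^{-1}\|\le C(\eta+C_\eta/N).$$
Choose $\eta$, and then $N$, so that this is at most $1/2$. The same $N$ works from any level, and with (15) this proves (2). $\square$

**Proof of Theorem 1.** The contraction on $E^h$ is Proposition 3.2. Let $E^u_n$ be the space of vectors in $\mathcal B_n$ which have a backward orbit tending to zero. Clearly $D_{m,n}E^u_m=E^u_n$.

If $v\in E_n^u\cap E_n^h$, then its backward orbit is horizontal, because the maps $\bar D_{m,n}$ are injective. By (8), $v=0$.

Let $w\in\mathcal B_n$, with class $z$ in the quotient. For $m<n$ choose a representative $v^m$ of $\bar D_{m,n}^{-1}z$ with at most twice its norm. By Theorem 2,
$$\|D_{m,k}v^m\|\le C\theta^{n-k}\|z\|\qquad(m\le k\le n).$$
Let $m\to-\infty$. By Montel's theorem and a diagonal argument, these vectors converge locally uniformly, for every $k$, along a subsequence. Both $D_{k,k+1}v$ and $\ell_v$ depend continuously on the values of $v$ on a compact subset of $U_k^2$. So the limit is a backward orbit which tends to zero, and it ends at a vector $u\in E^u_n$ with
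$$u-w\in E_n^h,\qquad\|u\|\le C\operatorname{dist}(w,E^h_n).$$

Hence $\mathcal B_n=E^h_n\oplus E_n^u$, with uniformly bounded projections, and $\dim E^u_n=b$. On $E_n^u$ the norm is comparable to the distance to $E_n^h$, so the expansion follows from (2). $\square$

The construction of $E^u$ used neither real symmetry nor Proposition 3.2. Complex bi-infinite towers therefore have the same uniform splitting and expansion, with the bound (8) on $E^h$.

**Proof of Corollary 3.** A direction $v\in\mathbb C^b$ is a locally constant vector in $\mathcal B_0$. Let $\phi=z^{d_i-2}$ on the $i$th plane and $\phi=0$ on the others. For $k\ge1$ the differential $f_*^k\phi$ is rational, has its poles in $P$, and is $O(1/z)$ at infinity. So it pairs to zero with $\nu_v$, and
$$\ell_v(\phi)=\langle\nu_v,\phi\rangle=-\pi v_i/d_i .$$
The functional $u\mapsto\ell_u(\phi)$ has norm at most $C$ and vanishes on $E_0^h$. Hence $|v|\le C\operatorname{dist}(v,E_0^h)$. Now apply (2) and (1). The last assertion follows from the Appendix. $\square$

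## Appendix: Real maps give towers

Here the degrees are even. We quote the real and complex a priori bounds in their eventually universal form. They go back to Sullivan [Su]. For multimodal maps with arbitrary combinatorics, see Shen [Sh] and Clark, van Strien and Trejo [CST], and also [Wa].

**Proposition A.1.** *There is $L_0$, depending only on the degrees, with the following property. For every $m>0$ there is $n(m)$ such that, if $f$ is real and infinitely renormalizable with $\operatorname{mod}(V_i\setminus U_i)\ge m$ for all $i$, then $\mathcal R^nf$ has a real $L_0$-bounded representative for $n\ge n(m)$. The rescaling factors tend to zero as $n\to\infty$, uniformly in $f$.*

It remains to arrange the unbranched condition. Call a level *satellite* if two intervals of its cycle share a periodic endpoint. The union of these two intervals has half the period, so a satellite level is a period doubling of the preceding one.

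**Lemma A.2.** *Let $g$ be a real representative of $\mathcal R^nf$, with $U^k=g^{-k}V_g$. Then $U^{2b}\cap P_f=P_g$, unless level $n$ is satellite and level $n+1$ is not.*

*Proof.* Work in one plane. Let $p$ be the period of the cycle, so that $f^p=g^b$ on $U^b$. Let $I=K_g\cap\mathbb R$. Every real fixed point of $f^p$ in $U^b$ belongs to $I$.

Suppose that $y\in P_f\cap U^{2b}$ lies in another interval $J$ of the cycle. The set $U^{2b}\cap\mathbb R$ is an interval, so it contains the endpoint $x$ of $J$ nearest to $I$. The point $f^p(x)\in U^b$ is the periodic endpoint of $J$, so it belongs to $I$. Thus level $n$ is satellite.

If level $n+1$ is also satellite, then $y$ and $f^p(y)$ are separated by a fixed point of $f^p$ in the interior of $J$. That point lies in $U^b$, and so in $I$, which is impossible. $\square$

The exceptional case cannot occur at two consecutive levels. At the other levels, restrict the representative of Proposition A.1 to $U^{2b+1}\to U^{2b}$. This restriction is $L$-bounded for a universal $L$. It is unbranched by Lemma A.2 and because $P_f$ contains no periodic points. For a universal $N$, its range lies inside the domain $U^{b+3}$ of any such representative at least $N$ levels above. Selecting non-exceptional levels with gaps $N$ or $N+1$ gives an $L$-tower. This applies to every orbit of the full horseshoe, and to the forward orbit of every real infinitely renormalizable member of the polynomial family.
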